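\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\s}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\renewcommand{\div}{\operatorname{div}}

\title[Classification of first singularities]{Classification of first singularities for the 3D compressible Euler equations in radial symmetry}
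\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the first singularities of radially symmetric solutions of the 3D isentropic Euler equations with smooth, localized, non-vacuous data of any size, for adiabatic exponents $\frac97\le\gamma\le2$. Either the gas implodes at the center, and the density grows at least like a fixed negative power of the time to blowup, or the center stays regular and a shock forms at a positive radius.
\end{abstract}

\maketitle

\section{Introduction}

We study the isentropic Euler equations on $\R^3$,
\begin{equation}\label{eq:euler}
\pa_t\rho+\div(\rho\uu)=0,\qquad \pa_t(\rho\uu)+\div(\rho\uu\otimes\uu)+\nabla p=0,\qquad p=\tfrac1\gamma\rho^\gamma .
\end{equation}
Throughout, the data $(\uu_0,\rho_0)$ are $C^\infty$, satisfy $\rho_0>0$, and equal a constant state $(0,\bar\rho)$ outside a ball. There is then a unique smooth solution on a maximal interval $[0,T)$, and it equals $(0,\bar\rho)$ outside a ball that expands at finite speed. If $T<\infty$, which happens for a large class of data \cite{Si}, then
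\begin{equation}\label{eq:criterion}
|\uu|+\rho+\rho^{-1}+|\nabla\uu|+|\nabla\rho|\quad\text{is unbounded on }\R^3\times[0,T);
\end{equation}
see \cite{Ka,Ma}. This criterion does not say \emph{how} the solution breaks down.

Two mechanisms have been studied in depth. In \emph{shock formation}, acoustic characteristics collapse onto each other while $\uu$ and $\rho$ stay bounded. In an \emph{implosion}, the density becomes infinite at a point. Chen, Cialdea, Shkoller, and Vicol \cite{CCSV} proved that an implosion can also make the vorticity blow up, and they raised the problem of listing all first singularities that smooth data can reach. Cicortas, Rodnianski, and Sandine \cite{CRS} point out that no general classification is available in dimension $d\ge2$, even for radial isentropic flows.

The goal of this paper is to give such a classification for radial flows in three dimensions; see Theorem~\ref{thm:main} below.

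\subsection{The radial ansatz}
Let $R=|x|$, $\uu=u(R,t)\,x/R$, and $\rho=\rho(R,t)$. Introduce the rescaled sound speed, the Riemann variables, and the acoustic vector fields
\[
\al=\tfrac{\gamma-1}2,\qquad \s=\tfrac1\al\rho^\al,\qquad z=u-\s,\qquad w=u+\s,\qquad L_\pm=\pa_t+(u\pm\al\s)\pa_R .
\]
Then \eqref{eq:euler} becomes
\begin{equation}\label{eq:riemann}
L_-z=\frac{2\al u\s}{R},\qquad L_+w=-\frac{2\al u\s}{R}.
\end{equation}
The integral curves of $L_-$ and $L_+$ are the \emph{incoming} and \emph{outgoing} characteristics. We call the line $\{R=0\}$ the \emph{axis}.

\subsection{The main result}

\begin{theorem}[\bf Main result]\label{thm:main}
Let $\frac97\le\gamma\le2$. There exists $\nu=\nu(\gamma)>0$ such that every radial solution of \eqref{eq:euler} with data as above and $T<\infty$ satisfies exactly one of the following.
\begin{itemize}
\item[(I)] \emph{Implosion at the center.} We have $\rho(0,t)\to\infty$ as $t\to T$, the velocity is unbounded, and
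\begin{equation}\label{eq:gap}
\|\rho(\cdot,t)\|_{L^\infty}\ge(T-t)^{-\nu}\qquad\text{for all $t$ close to $T$.}
\end{equation}
\item[(II)] \emph{Shock formation away from the center.} There exist $\delta,C_0>0$ such that on $\R^3\times[0,T)$
\[
|\uu|+\rho+\rho^{-1}\le C_0,\qquad \div\uu\le C_0,\qquad
|\nabla\uu|+|\nabla\rho|\le\begin{cases}C_0,&|x|\le\delta,\\ C_0(T-t)^{-1},&|x|>\delta.\end{cases}
\]
Moreover, for one choice of sign there is an integral curve of $L_\pm$, ending at a point $(R_*,T)$ with $R_*\ge\delta$, along which
\begin{equation}\label{eq:collapse}
\pa_R(u\pm\al\s)\le-\frac1{C_0(T-t)}\qquad\text{for all $t$ close to $T$.}
\end{equation}
\end{itemize}
\end{theorem}

The left side of \eqref{eq:collapse} is the logarithmic rate of change of the spacing between neighboring characteristics, so this spacing tends to zero at time $T$. The range of $\gamma$ contains $\frac43$, the diatomic exponent $\frac75$, and the monatomic exponent $\frac53$.

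\begin{remark}[\bf The only singularity at the center is a strong implosion]
The theorem makes no assumption of smallness, monotonicity, or self-similarity. It excludes a shock that first forms exactly at the center, a central density that vanishes or oscillates without a limit, and implosions that are slower than every power. In particular, the gradient stays bounded near the center as soon as $\liminf_{t\to T}\rho(0,t)<\infty$ or $\liminf_{t\to T}(T-t)^\nu\|\rho(\cdot,t)\|_{L^\infty}<1$.
\end{remark}

\begin{remark}[\bf What is not claimed]
In case (I) we do not exclude further singularities at the same time $T$. We do not treat non-radial flows, the case $d=2$, or other values of $\gamma$. The range of $\gamma$ is dictated by Lemma~\ref{lem:algebra} and is not optimal. Our method does need some upper bound on $\gamma$, in view of the continuous cavitating flows that Jenssen and Johnson \cite{JJ} found, with numerical assistance, for $\gamma$ larger than about $8.72$.
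\end{remark}

\subsection{Recent results concerning singularity formation}

\subsubsection{Shock formation}
In one dimension the picture is complete. Vacuum cannot form before a shock \cite{Ch17}, and breakdown is governed by the Riccati equations of Lax \cite{La}. In three dimensions, shock formation has been described for open sets of data in \cite{Chr07,BSV,LS}, and breakdown for all nontrivial small irrotational data is proved in \cite{KWYY}. For large radial data, Riccati equations have been used away from the center \cite{CYZ} and for supersonic expanding or inward waves \cite{CCW,CEHS1,CEHS2}.

\subsubsection{Implosions}
Smooth self-similar implosions were discovered by Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS}; see also \cite{BCG,CCSV}, and \cite{JT} for profiles of limited regularity. Their instability to shock formation is proved in \cite{CRS}, and stable non-isentropic implosions are constructed in \cite{CSV}. These works analyze particular profiles and their perturbations, whereas Theorem~\ref{thm:main} concerns an arbitrary solution.

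\section{Main ideas of the proof and comparison with previous results}

\subsection{Scale-invariant variables}
Set
\[
l=\tfrac1\al\in[2,7],\qquad k=\tfrac{l+1}2\in[\tfrac32,4],\qquad \kappa=k^2+3k-2 .
\]
The equations are invariant under independent dilations of $R$ and $t$, with $u$ and $\s$ scaling like $R/t$. We use the invariant quantities
\[
v=\frac u\s,\qquad X=1-v,\qquad Z=\frac{Rz_R}\s,\qquad W=\frac{Rw_R}\s,\qquad N=v+Z,\qquad D_\pm=\frac R{\al\s}L_\pm .
\]
Along a characteristic, $D_\pm=d/d\eta$, where $d\eta=\al\s R^{-1}dt$. The \emph{length} of a characteristic arc always means $\int d\eta$. An arc that touches the axis has infinite length.

From \eqref{eq:riemann} we obtain
\begin{equation}\label{eq:first}
\begin{aligned}
D_-\log R&=lv-1,& D_-z&=2v\s,& D_-\log\s&=-2v-W,& D_-v&=2v^2-XW,\\
D_+\log R&=lv+1,& D_+z&=2N\s,& D_+\log\s&=-2v-Z,& D_+v&=2v^2+(1+v)Z.
\end{aligned}
\end{equation}
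Since $u-\al\s=\al(kz+(k-1)w)$ and $u+\al\s=\al((k-1)z+kw)$, differentiating \eqref{eq:riemann} gives
\begin{subequations}
\begin{align}
D_-Z&=-kZ^2+2kvZ-2v+\big((2-k)Z+1+v\big)W,\label{eq:Z}\\
D_+W&=-kW^2+2kvW+2v+\big((2-k)W-X\big)Z.\label{eq:W}
\end{align}
\end{subequations}
The time reversal $(t,u)\mapsto(-t,-u)$ exchanges these two equations. We also record the commutator
\begin{equation}\label{eq:comm}
\begin{aligned}
[D_-,D_+]={}&\big(3lv-1+(k-1)D_-\log\s+kD_+\log\s\big)D_+\\
&-\big(3lv+1+kD_-\log\s+(k-1)D_+\log\s\big)D_- .
\end{aligned}
\end{equation}

An outgoing wave may be arbitrarily steep, so we remove $W$ from \eqref{eq:Z}. Suppose $v<1$, that is, $z=-X\s<0$. Substituting $W=(2v^2-D_-v)/X$ yields
\[
XD_-N=\big((k-2)N-kv\big)D_-v-\cP,
\]
where
\[
\cP=kXN^2-\big(4k-(6k-4)v\big)vN+2v+(3k-4)v^2-(5k-2)v^3 .
\]
The function $G(v)=\int_0^v(v-\tau)(1-\tau)^{-k}d\tau$ satisfies
\[
XG'=(k-2)G+v,\qquad X^{2-k}=1+(k-2)v+(k-1)(k-2)G .
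\]
Therefore
\begin{equation}\label{eq:q}
q=X^{k-2}(N+kG)\qquad\text{solves}\qquad D_-q=-X^{k-3}\cP .
\end{equation}
On the axis, $q=v=0$. We measure the distance to a constant state by $\mu=|q|+|v|$.

\subsection{Two key observations}
Let $\cN$ be the backward sound cone of the point $(0,T)$.

The first observation is that the quantity
\begin{equation}\label{eq:H}
H=(1-2kq)|z|^{2k}
\end{equation}
is \emph{nondecreasing along every incoming characteristic inside $\cN$}. It equals $\s^{2k}$ on the axis, and near the vertex $\log H$ increases at a rate comparable to $\mu^2$. For the linear wave equation in $\R^3$, the analogous quantity is constant along incoming rays; this is Kirchhoff's formula. Thus either the density grows like a power along $\cN$, or $\mu$ is small on $\cN$ at most scales.

Smallness on $\cN$ does not by itself control the interior, because waves could keep focusing at the center on much smaller scales. The second observation is that \emph{Bernoulli's law rules this out}. It forces the time average of $\s^2$ on the axis to be close to the value of $\s^2$ on $\cN$. Hence $H$ is almost constant along some incoming characteristic all the way to the axis, and along that characteristic $\mu$ is small at every scale. This is enough to start a bootstrap.

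\subsection{Outline and comparison}
In Section~\ref{sec:cone} we prove universal bounds inside $\cN$ and the monotonicity of $H$. In Section~\ref{sec:regularity} we prove an $\e$-regularity theorem at the center. In Section~\ref{sec:proof} we treat the region away from the center and conclude. The algebraic inequalities are verified in Appendix~\ref{app}.

Several ingredients have antecedents. The removal of $W$ in \eqref{eq:q} is the device of Lax \cite{La}, adapted to radial flows in \cite{CYZ}. Section~\ref{sec:proof} is a variant of the one-dimensional arguments in \cite{La,Ch17}. Power-weighted bounds for the Riemann variables, such as \eqref{eq:zbound}, are in the spirit of Tsuge \cite{Ts}. Lemma~\ref{lem:universal} is a comparison with affine solutions of Kidder type \cite{Ki}. The damping of second derivatives in Lemma~\ref{lem:second} is the analogue, near a constant state, of the repulsivity used in \cite{MRRS,CCSV,CRS}, and our choice of a good scale is the argument of Pliss's lemma \cite{Pl}. Finally, the idea of an extension principle at the center that is based on the backward cone goes back to Christodoulou's work on self-gravitating scalar fields \cite{Chr93}.

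\subsection{Notation}
The positive constants $c$ and $C$, and those implicit in $O(\cdot)$, depend only on $\gamma$ unless we say otherwise. The constant $C_\Lambda$ may also depend on a parameter $\Lambda$, and $C_0$ may depend on the solution. All of them may change from line to line.

\section{Monotonicity in the backward sound cone}\label{sec:cone}

\subsection{The cone}
By \eqref{eq:riemann}, $L_-z>0$ where $z=0$, and $L_+w>0$ where $w=0$. So $z$ cannot become negative along an incoming characteristic, and a positive $w$ stays positive along an outgoing one. Where $z<0$, we set $\lambda=-\log(|z|R^{1/2})$. Then
\begin{equation}\label{eq:lambda}
D_-\lambda=\frac{1+(3-l)v+lv^2}{2X}>0,
\end{equation}
because $(3-l)^2<4l$. Since the solution is constant outside a fixed ball, it follows that
\begin{equation}\label{eq:zbound}
z\ge-C_0(1+R^{-1/2})\qquad\text{for all }R>0,\ t<T .
\end{equation}
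As $u-\al\s\ge z$, we get $L_-(R^{3/2})\ge-C_0$ on bounded sets.

Label each incoming characteristic by its initial radius $\xi$. Those that reach the axis before time $T$ form an interval $0<\xi<\xi_*$ with $\xi_*<\infty$, and their arrival times fill $(0,T)$. Let $\cN$ be the characteristic with label $\xi_*$. It does not reach the axis before time $T$, since otherwise its outer neighbors would. Letting $\xi\uparrow\xi_*$, we find that
\begin{equation}\label{eq:Rbound}
R^{3/2}\le C_0(T-t)\qquad\text{on }\cN .
\end{equation}
Conservation of energy bounds $\rho$ in $L^\gamma_{\rm loc}$, so the mass enclosed by $\cN$ tends to zero. The mass enclosed by an outgoing characteristic increases. Hence every outgoing characteristic that starts on the axis meets $\cN$ before time $T$.

Let $\cD$ be the union of these outgoing arcs, from the axis to $\cN$, with their endpoints. Each point of $\cD\setminus\cN$ has an emission time $t_e$ and an arrival time $t_a\in[t_e,T)$, at which its outgoing and incoming characteristics meet the axis. Since $z<0<w$ on the axis, we have $|v|<1$ on $\cD\setminus\cN$.

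\subsection{Universal bounds}

\begin{lemma}\label{lem:universal}
In $\cD$ we have $|v|\le1/\sqrt3$, $\ N\ge2v-1$, and $D_-v\ge-1$.
\end{lemma}

\begin{proof}
By continuity, it suffices to work in $\cD\setminus\cN$. Let $A=Z+1-v$ and $B=1+v-W$. Both equal $1$ on the axis. From \eqref{eq:first} and \eqref{eq:Z},
\[
D_-A=\big(2(1+v)-kZ+(k-2)B\big)A-\big(2+(k-2)X\big)B,
\]
and $2+(k-2)X>0$ because $0<X<2$.

Suppose that $\min(A,B)\le0$ somewhere in a compact triangle $\{0\le t_e\le t_a\le t'\}$, where $t'<T$. Choose such a point with $t_a-t_e$ minimal. If $A\le0$ there, follow the incoming characteristic forward. Along it $t_a-t_e$ decreases, so $A$ and $B$ are positive. But the linear equation above then forces $A<0$, a contradiction. The case $B\le0$ follows by time reversal.

Hence $Z>v-1$ and $W<1+v$. By \eqref{eq:first}, $D_\pm v\ge3v^2-1$. If $v>1/\sqrt3$ at some point, this persists forward along the incoming characteristic. If $v<-1/\sqrt3$, this persists backward along the outgoing one. Both are impossible, since $v=0$ on the axis.
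\end{proof}

In particular $|D_-\log R|\le C$ in $\cD$, so by \eqref{eq:Rbound} the cone $\cN$ has infinite length.

\subsection{The monotone quantity}
Let $\chi=2kq-1$, and define
\begin{align*}
Y&=X^{2-k}\chi=2kN-1-(k-2)v+\kappa G,\\
V&=X(lv-1)+2v=-1+(2k+2)v-(2k-1)v^2 .
\end{align*}
By \eqref{eq:first}, $D_-\log|z|=-2v/X$ and $D_-\log(R/|z|)=V/X$. Together with \eqref{eq:q}, this gives
\begin{align}
D_-H&=2kX^{k-3}|z|^{2k}\,\cB,& \cB&=\cP+2vY,\label{eq:DH}\\
D_-\big(\chi|z|/R\big)&=-X^{k-3}(|z|/R)\,\cF,& \cF&=2k\cP+VY.\label{eq:DF}
\end{align}
The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:algebra}
Let $\frac32\le k\le4$ and $|v|\le\frac35$.
\begin{itemize}
\item[(a)] If $N\ge2v-1$, then $\cB\ge c(N^2+v^2)$.
\item[(b)] If $Y\ge0$, then $\cF\ge0$.
\end{itemize}
\end{lemma}

Thus $\cB\ge c\mu^2$ in $\cD$, and $H$ is nondecreasing along incoming characteristics. In order to take its logarithm, we need $H$ to be positive.

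\begin{lemma}\label{lem:positive}
There exists $c_0=c_0(\gamma)\in(0,\frac12)$ such that the inequality $\chi<-c_0$ is preserved along incoming characteristics in $\cD$, and holds at some point of $\cN\cap\cD$.
\end{lemma}

\begin{proof}
If $\chi\ge-\frac12$, then $q\ge\frac1{4k}$, and so
\begin{equation}\label{eq:chi}
D_-\chi=-2kX^{k-3}\cB+4kvX^{-1}\chi\le-c+C|\chi| .
\end{equation}
Choose $c_0$ so that the right side is at most $-c/2$ when $|\chi|\le c_0$. It remains to show that $\chi<0$ somewhere on $\cN\cap\cD$. If not, \eqref{eq:DF} and Lemma~\ref{lem:algebra}(b) give $0\le\chi\le C_0R/\s$ there. Hence $\int_{\cN\cap\cD}\chi\,d\eta\le C_0\int dt<\infty$. Integrating \eqref{eq:chi} over the infinite length of $\cN$ gives $\chi\to-\infty$, a contradiction.
\end{proof}

Fix a point $Q_0\in\cN\cap\cD$, and a short outgoing arc $\cS_0\subset\cD$ that ends at $Q_0$ and on which $\chi<-c_0$. Let $\cD_0\subset\cD$ be the union of the incoming characteristics issuing from $\cS_0$. From now on, $\eta$ is measured along $\cN$ from $Q_0$.

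In $\cD_0$, the pair $(q,v)$ lies in a rectangle
\[
\cK=\big\{-C\le q\le\tfrac{1-c_0}{2k},\ |v|\le\tfrac35\big\}
\]
that depends only on $\gamma$. Let $h=\log H=2k\log\s+O(\mu)$. In $\cD_0$ we have
\begin{equation}\label{eq:mono}
c\mu^2\le D_-h\le C\mu^2,\qquad c\le D_-\lambda\le C,\qquad |D_+\lambda|\le C .
\end{equation}
Moreover, along any incoming characteristic in $\cD_0$,
\begin{equation}\label{eq:pointwise}
\mu(\eta)^3\le C\big(h(\eta+1)-h(\eta-1)\big).
\end{equation}
Indeed, $|D_-q|\le C$ and $D_-v\ge-1$. So $\mu\ge\mu(\eta)/4$ on an interval of length $c\mu(\eta)$ on one side of $\eta$, and we integrate \eqref{eq:mono} over that interval.

\section{Regularity at the center}\label{sec:regularity}

The goal of this section is to prove the following criterion.

\begin{proposition}[\bf $\e$-regularity]\label{prop:reg}
There exists $\e=\e(\gamma)>0$ with the following property. If
\begin{equation}\label{eq:slow}
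\liminf_{\eta\to\infty}\frac h\eta<\e\qquad\text{along }\cN,
\end{equation}
then for some $\delta>0$ the functions $\s$, $\s^{-1}$, $u/R$, $u_R$, $\s_R$ are bounded on $\{R\le2\delta,\ t<T\}$.
\end{proposition}

\subsection{Second derivatives}
By \eqref{eq:DH}, we have $D_-h=F(q,v)$ wherever $(q,v)\in\cK$. Here $F$ is smooth, with $F=O(\mu^2)$ and $\nabla F=O(\mu)$. Define
\[
g=X^{k-1}D_+h+k\int_0^v(1-\tau)^{k-2}F(q,\tau)\,d\tau .
\]

\begin{lemma}\label{lem:second}
Wherever $(q,v)\in\cK$, inside or outside $\cD$, we have
\begin{subequations}
\begin{align}
|D_+h|+|D_+q+2q|+|D_+v+v-q|&\le C(|g|+\mu^2),\label{eq:out}\\
|D_-g+g|&\le C\mu(\mu+|g|),\label{eq:in}\\
|D_-\log(X^{k-1}D_+\xi)+1|&\le C\mu.\label{eq:spread}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
The integral in the definition of $g$ is $O(\mu^3)$, and $N=q+O(\mu^2)$. From \eqref{eq:H} and \eqref{eq:first},
\[
D_+q=-(1-2kq)\Big(\frac{D_+h}{2k}+\frac{2N}X\Big),\qquad D_+v=(1+v)N-vX .
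\]
This proves \eqref{eq:out}. Since $D_-\log\s=(D_-v-2v)/X$, the commutator \eqref{eq:comm} reads
\[
[D_-,D_+]=\big(-1+(k-1)X^{-1}D_-v+O(\mu)\big)D_+-\big(1+kX^{-1}D_-v+O(\mu)\big)D_- .
\]
Applying it to $\xi$, for which $D_-\xi=0$, gives \eqref{eq:spread}. Next apply it to $h$, and use that $D_+F=O(\mu(\mu+|g|))$ by \eqref{eq:out}. We obtain
\[
D_-(X^{k-1}D_+h)=-X^{k-1}D_+h-kX^{k-2}F\,D_-v+O(\mu(\mu+|g|)).
\]
The $D_-$ derivative of the integral in the definition of $g$ is $kX^{k-2}F\,D_-v+O(\mu^2)$. The terms containing $D_-v$ cancel, and \eqref{eq:in} follows.
\end{proof}

\subsection{Smallness on a long outgoing arc}
Let $\Lambda\ge1$ and $\e\in(0,1)$ be parameters, to be fixed below, and assume \eqref{eq:slow}. Then $h-\e\eta$ is unbounded below on $\cN$. So there are arbitrarily large $\eta_1$ such that
\[
h(\eta_1)-h(\eta)\le\e(\eta_1-\eta)\qquad\text{for }0\le\eta\le\eta_1 .
\]
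Let $Q^b$ be the point of $\cN$ with $\eta=\eta_1-\Lambda-1-b\ge0$, and let $Q=Q^0$. By the monotonicity of $h$ and \eqref{eq:pointwise},
\begin{equation}\label{eq:oncone}
|h(Q^b)-h(Q)|+\mu(Q^b)\le C_\Lambda\e^{1/3}(1+|b|)\qquad\text{for }b\ge-\Lambda .
\end{equation}
(At points with $\eta<1$, the bound on $\mu$ is trivial once $\eta_1$ is large.)

Let $\cS$ be the outgoing arc of length $\Lambda$ that ends at $Q$. For large $\eta_1$, it lies in $\cD_0$. Given $P\in\cD_0$, let $P(s)$ be the point at distance $s$ before $P$ on its incoming characteristic. Here $0\le s\le s_P$, where $P(s_P)\in\cS_0$. Set
\[
m(P)=\sup_{0\le s\le s_P}\frac{h(P)-h(P(s))}{1+s}.
\]

\begin{lemma}\label{lem:arc}
If $\e$ is small depending on $\Lambda$ and $\gamma$, and $\eta_1$ is large, then
\[
m+\mu+|g|+|h-h(Q)|\le C_\Lambda\e^{1/3}\qquad\text{on }\cS .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:mono} and the Cauchy--Schwarz inequality, $\int_0^s\mu(P(s'))\,ds'\le C\sqrt{m(P)}\,(1+s)$. Choose $m_0=m_0(\gamma)>0$ so small that, when $m(P)\le m_0$, this integral multiplied by the constant in Lemma~\ref{lem:second} is at most $(1+s)/8$. For such $P$, integrating \eqref{eq:in} from $\cS_0$ and using $\mu^2\le CD_-h$ gives
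\begin{equation}\label{eq:gback}
|g(P(s))|\le Ce^{s/4}\Big(m(P)+e^{-s_P/8}\max_{\cS_0}|g|\Big),
\end{equation}
while \eqref{eq:spread} gives
\begin{equation}\label{eq:contract}
D_+\xi(P)\le Ce^{-7s/8}D_+\xi(P(s)).
\end{equation}

Let $P_\ell\in\cS$ be the point at distance $\ell\in[0,\Lambda]$ from $Q$. The function $m(P_\ell)$ is continuous, and $m(P_0)\le\e(\Lambda+1)$. We make the bootstrap assumption that $m(P_{\ell'})\le m_0$ for $0\le\ell'\le\ell$.

For $b\ge0$, let $\cS^b$ be the outgoing arc that joins the incoming characteristic through $P_\ell$ to $Q^b$. Its points have the form $P_{\ell'}(s)$, with $\ell'\le\ell$ and $s=s(\ell',b)$. The length element of an outgoing arc is $d\xi/D_+\xi$. By \eqref{eq:contract}, the length element of $\cS^b$ is therefore at most $Ce^{-7s/8}d\ell'$, and the length of $\cS^b$ is at most $C\Lambda$. Comparing the values of $\lambda$ at $Q$, $Q^b$, $P_{\ell'}$ and $P_{\ell'}(s)$ by means of \eqref{eq:mono}, we obtain
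\begin{equation}\label{eq:bs}
b\le C\big(s(\ell',b)+\Lambda\big).
\end{equation}
Taking $Q^b=Q_0$ shows that $s_{P_{\ell'}}$ is large when $\eta_1$ is large. So we may assume that the last term in the parentheses of \eqref{eq:gback} is at most $\e$. Then
\[
\int_{\cS^b}|g|\,d\eta\le CI(\ell),\qquad\text{where}\quad I(\ell)=\int_0^\ell\big(m(P_{\ell'})+\e\big)\,d\ell' .
\]

Since $\mu\le C$, the bound \eqref{eq:out} gives $|D_+h|+|D_+q|+|D_+v|\le C(|g|+\mu)$. Gr\"onwall's inequality along $\cS^b$, starting from $Q^b$, yields
\begin{equation}\label{eq:sideways}
\mu+|h-h(Q^b)|\le C_\Lambda\big(\mu(Q^b)+I(\ell)\big)\qquad\text{on }\cS^b .
\end{equation}
We use this on $\cS^b$ and on $\cS^0$, together with \eqref{eq:oncone}. With $s=s(\ell,b)$, the result is
\[
h(P_\ell)-h(P_\ell(s))\le C_\Lambda\big(\e^{1/3}(1+b)+I(\ell)\big).
\]
As $b$ varies, $s$ takes every value in $[0,s_{P_\ell}]$. Hence \eqref{eq:bs} implies $m(P_\ell)\le C_\Lambda(\e^{1/3}+I(\ell))$, and Gr\"onwall's inequality in $\ell$ gives $m(P_\ell)\le C_\Lambda\e^{1/3}$. For small $\e$, this closes the bootstrap. The remaining bounds follow from \eqref{eq:gback} with $s=0$ and \eqref{eq:sideways} with $b=0$.
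\end{proof}

\subsection{Smallness on an entire incoming characteristic}

\begin{lemma}\label{lem:quiet}
Given $\theta>0$, one can choose $\Lambda$ and then $\e$, depending only on $\theta$ and $\gamma$, so that the following holds for large $\eta_1$. We have $\mu+|g|<\theta$ on $\cS$, and there is an incoming arc $\cN_1$, which starts on $\cS$ and reaches the axis before time $T$, on which $\mu<\theta$.
\end{lemma}

\begin{proof}
By scaling, we may assume that $R(Q)=1$ and $h(Q)=0$. We write $o(1)$ for quantities that tend to zero as $\e\to0$ with $\Lambda$ fixed, uniformly in the solution.

Let $\Gamma$ be the path that runs along $\cS$ from $P_\Lambda$ to $Q$, and then along $\cN$ to $Q^{-\Lambda}$. By Lemma~\ref{lem:arc} and \eqref{eq:oncone}, on $\Gamma$ we have $\s=1+o(1)$, $u=o(1)$, and $h=o(1)$. By \eqref{eq:first}, both endpoints of $\Gamma$ have $R=e^{-\Lambda}(1+o(1))$. The time elapsed along $\Gamma$ is $2l(1-e^{-\Lambda})+o(1)>2$. Choose a point $P'\in\cD_0\setminus\cN$ so close to $Q^{-\Lambda}$ that these statements remain true when $\Gamma$ is extended to $P'$.

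Follow the incoming characteristics from $P_\Lambda$ and from $P'$ to the axis, which they reach at times $t_1,t_2<T$. On these two arcs $h$ is nondecreasing, so $\s\ge c$. By \eqref{eq:mono}, on each of them
\begin{equation}\label{eq:tail}
\int(1+\s^2)\,dt\le C\int\s R\,d\eta\le C\int e^{-2\lambda}\,d\eta\le Ce^{-\Lambda}.
\end{equation}
In particular, $t_2-t_1\ge1$ if $\Lambda$ is large.

By the momentum equation, there is a potential $\phi$ that satisfies Bernoulli's law
\[
\phi_R=u,\qquad \phi_t=-\tfrac12u^2-\tfrac\al2(\s^2-1).
\]
Along $\Gamma$ it changes by $o(1)$. Along the two incoming arcs, $|L_-\phi|\le C(1+\s^2)$, so it changes by $O(e^{-\Lambda})$. Since $u=0$ on the axis,
\[
\frac\al2\int_{t_1}^{t_2}\big(\s(0,t)^2-1\big)\,dt=\phi(0,t_1)-\phi(0,t_2)\le Ce^{-\Lambda}+o(1).
\]
Hence $h(0,t_3)=2k\log\s(0,t_3)\le Ce^{-\Lambda}+o(1)$ for some $t_3\in[t_1,t_2]$.

The incoming characteristic that arrives at $(0,t_3)$ crosses $\cS$. Let $\cN_1$ be its part after the crossing. By Lemma~\ref{lem:arc}, $h\ge-o(1)$ already one unit of length before the crossing. As $h$ is monotone, \eqref{eq:pointwise} gives $\mu^3\le Ce^{-\Lambda}+o(1)$ on $\cN_1$. It remains to take $\Lambda$ large and then $\e$ small.
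\end{proof}

\subsection{The proof of Proposition~\ref{prop:reg}}
We apply Lemma~\ref{lem:quiet} with a small $\theta=\theta(\gamma)$, determined below. Extend $\cS$ slightly beyond $\cN$, keeping $\mu+|g|<\theta$. Let $\cS'$ be the part of the extended arc between $\cN_1$ and its outer endpoint. Let $\cO$ be the union, for $t<T$, of the incoming characteristics issuing from $\cS'$. Followed backward, an outgoing characteristic stays in $\cO$ until it meets $\cN_1$ or the axis.

All suprema below are first taken over the compact set $\cO\cap\{t\le t'\}$, where $t'<T$. The resulting bounds do not depend on $t'$.

\subsubsection*{Step 1: Smallness}
Let $M=\sup(\mu+|g|)$. As long as $M$ is small, Lemma~\ref{lem:second} applies. Integrating \eqref{eq:in} from $\cS'$ gives $|g|\le\theta+CM^2$. Next we integrate the damped triangular system \eqref{eq:out} for $(q,v)$, starting from $\cN_1$ or from the axis, and find $\mu\le C(\theta+M^2)$. If $\theta$ is small, a continuity argument in $t'$ gives $\mu+|g|\le C\theta$ throughout $\cO$. In particular,
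\begin{equation}\label{eq:straight}
D_\pm\log R=\pm1+O(\theta)\qquad\text{in }\cO .
\end{equation}

\subsubsection*{Step 2: Linear vanishing at the axis}
The solution is smooth before time $T$, so $(\mu+|g|)/R$ is bounded on each compact part of $\cO$. In particular, it is bounded on $\cS'\cup\cN_1$. By \eqref{eq:out} and \eqref{eq:straight},
\begin{equation}\label{eq:weighted}
\sup R^{-j}\mu\le C_0+C\sup R^{-j}|g|,\qquad j\in\{\tfrac23,1\}.
\end{equation}
By \eqref{eq:in} and \eqref{eq:straight}, the function $R^{-2/3}g$ is damped along incoming characteristics at the rate $\frac13+O(\theta)$. Therefore
\[
\sup R^{-2/3}|g|\le C_0+C\theta\sup R^{-2/3}(\mu+|g|).
\]
For small $\theta$, these two bounds give $\mu+|g|\le C_0R^{2/3}$. Returning to \eqref{eq:in}, we find
\[
|D_-(g/R)|\le CR^{-1}\mu(\mu+|g|)\le C_0R^{1/3},
\]
and the right side is integrable in $\eta$ by \eqref{eq:straight}. So $|g|\le C_0R$, and \eqref{eq:weighted} yields $|v|+|Z|\le C_0R$. It follows that $D_-\log|z|$ is integrable as well. Hence $\s$, $\s^{-1}$, $u/R$ and $z_R$ are bounded in $\cO$.

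\subsubsection*{Step 3: The outgoing wave}
Equation \eqref{eq:W} now gives
\[
\big|D_+(W/R)+(1+O(\theta))\,W/R\big|\le C_0+kR\,(W/R)^2 .
\]
The quantity $W/R=w_R/\s$ is bounded on $\cN_1$, and also on the axis, where $w_R=z_R$. Since $R$ increases along outgoing characteristics in $\cO$, a continuity argument shows that $w_R$ is bounded in $\cO\cap\{R\le R_0\}$ for some small $R_0>0$.

Let $\cN'$ be the outer boundary of $\cO$, along which $R$ decreases. Suppose that $R\to0$ along $\cN'$ as $t\to T$. Then $\cN$ and $\cN'$ would merge in finite time within a region where their speed is uniformly Lipschitz in $R$, which is impossible. Hence $\cO$ contains a set $\{R\le2\delta,\ T-\delta\le t<T\}$ with $0<2\delta\le R_0$. This proves Proposition~\ref{prop:reg}.\qed

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

The two alternatives clearly exclude each other. Let $\e$ be as in Proposition~\ref{prop:reg}.

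\subsection{Implosion}
Suppose that \eqref{eq:slow} fails. Then $h\ge\e\eta/2$ on $\cN$ for large $\eta$. On $\cN$ we also have $h=2k\log\s+O(1)$ and $\log(1/R)\le C\eta+C_0$. Therefore $\rho\ge C_0^{-1}R^{-3\nu}$ on $\cN$ for some $\nu=\nu(\gamma)>0$, and \eqref{eq:gap} follows from \eqref{eq:Rbound}.

Since $\log|z|$ grows linearly in $\eta$ and $D_-\log|z|=-2v/X$, we have $v\le-c$ at arbitrarily late points of $\cN$. So $u=v\s$ is unbounded.

Finally, given $M$, choose a point of $\cN\cap\cD$ at which $H>M$. The incoming characteristics that arrive at times close to $T$ pass near this point, and $H$ is nondecreasing along them. Hence $\s(0,t)^{2k}>M$ for all $t$ close to $T$. This proves (I).

\subsection{Shock formation}
Suppose that \eqref{eq:slow} holds. By Proposition~\ref{prop:reg}, it remains to study the region $\{R\ge\delta\}$. A characteristic followed backward from this region reaches $\{t=0\}$ or $\{R=\delta\}$, where $\s^{-1}$, $z$, $w$, $z_R$ and $w_R$ are bounded. In this subsection, the constants in $O(\cdot)$ may depend on the solution.

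By \eqref{eq:zbound}, $z\ge-C_0$. By \eqref{eq:riemann}, $w$ increases along an outgoing characteristic only where $u<0$, that is, where $w<-z$. Hence $w\le C_0$. As $z<w$, both functions are bounded.

Differentiating \eqref{eq:riemann} and using $L_-\log\s=-\al(w_R+2u/R)$, we get
\[
L_-z_R=-\al kz_R^2+\big((k-1)z_R-w/R\big)L_-\log\s+O(1+|z_R|).
\]
Let $f(\s)=\s^{k-1}\int_\s^1\tau^{1-k}d\tau$. It satisfies $\s f'=(k-1)f-\s$, and it is bounded on bounded sets because $k>1$. Define
\[
a_-=z_R-\frac1R\Big(\frac z{k-1}+2f(\s)\Big),\qquad a_+=w_R-\frac1R\Big(\frac w{k-1}-2f(\s)\Big).
\]
By the equation above and its time reversal,
\begin{equation}\label{eq:lax}
L_\pm(\s^{1-k}a_\pm)=\s^{1-k}\big(-\al ka_\pm^2+O(1+|a_\pm|)\big),\qquad L_+\log\s=-\al a_-+O(1).
\end{equation}

We first bound $\s$ from below. Let $\underline\s(t)=\underline\s_0e^{-2\al At}$, with $A$ large and $\underline\s_0>0$ small. We claim that
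\[
\s>\underline\s,\qquad \s^{1-k}a_-<A\,\underline\s^{1-k}.
\]
Both inequalities hold on $\{t=0\}\cup\{R=\delta\}$ and in the far field. Consider a point at the first time when one of them fails. If the second is an equality there, then $a_-\ge A$. Its left side then decreases along $L_-$ by \eqref{eq:lax}, while its right side increases, a contradiction. If $\s=\underline\s$ there, then $a_-\le A$, so $L_+\log(\s/\underline\s)>0$, again a contradiction. This proves the claim.

Now $y_\pm=-\s^{1-k}a_\pm$ satisfy $L_\pm y_\pm=\al k\s^{k-1}y_\pm^2+O(1+|y_\pm|)$, with $\s$ bounded above and below. Hence $y_\pm\ge-C_0$, which bounds $z_R$, $w_R$ and $\div\uu$ from above. Choose $A'$ larger than $\sup_{\delta\le R\le2\delta}|y_\pm|$, and so large that
\[
C_0^{-1}y_\pm^2\le L_\pm y_\pm\le C_0y_\pm^2\qquad\text{wherever }y_\pm\ge A' .
\]
Since $y_\pm$ is finite before time $T$, the first inequality gives $y_\pm\le C_0(T-t)^{-1}$. This is the gradient bound in (II).

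By \eqref{eq:criterion}, for one choice of sign there are points $(R_n,t_n)$ with $t_n\to T$ and $y_\pm(R_n,t_n)\to\infty$. Follow their characteristics backward. If $t_0$ is close to $T$ and $n$ is large, the second inequality gives
\[
\frac1{y_\pm}\le\frac1{y_\pm(R_n,t_n)}+C_0(t_n-t)\qquad\text{for }t_0\le t\le t_n .
\]
A subsequence of these curves converges to a characteristic in $\{R\ge2\delta\}$ along which $y_\pm\ge C_0^{-1}(T-t)^{-1}$ on $[t_0,T)$. This characteristic has bounded speed, so it has an endpoint $(R_*,T)$. Finally, $\pa_R(u\pm\al\s)$ is a combination of $z_R$ and $w_R$ with positive coefficients, and both are bounded above. Thus \eqref{eq:collapse} holds, and the proof of Theorem~\ref{thm:main} is complete.\qed

\appendix

\section{The proof of Lemma~\ref{lem:algebra}}\label{app}

We first bound $G$. For $v\ge0$, Taylor's formula gives
\begin{equation}\label{eq:Gplus}
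\tfrac12v^2+\tfrac k6v^3\le G\le\tfrac12v^2X^{-k}.
\end{equation}
For $v=-x\le0$, we use that $G$ is convex in $k$. It equals $x^2/2$ for $k=0$, and $x^2(3+2x)/(6X^2)$ for $k=4$. Therefore, for $x\le\frac35$,
\begin{equation}\label{eq:Gminus}
2G\le x^2\Big(1-\frac{kx(4+3x)}{12X^2}\Big)\le x^2\Big(1-\frac{3kx}{10X}\Big).
\end{equation}

\subsection{Proof of item (a)}
Expanding the definition of $\cB$, we find
\[
\cB=kXN^2+(6k-4)v^2N+\beta v^2,\qquad \beta=k-(5k-2)v+2\kappa G/v,
\]
where $\beta$ is continuous and $\beta(0)=k$. View this as a quadratic form in $(N,v)$ whose coefficients $kX$, $(3k-2)v$ and $\beta$ depend on $v$. It is positive definite at $v=0$, and at $v\neq0$ provided that
\begin{equation}\label{eq:disc}
\frac{X\beta}{kv^2}>\Big(3-\frac2k\Big)^2 .
\end{equation}

If $v=-x<0$, then \eqref{eq:Gminus} bounds the left side of \eqref{eq:disc} from below by
\[
x^{-2}+(3-k)x^{-1}+2-k+\tfrac3{10}\kappa .
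\]
This decreases in $x$. At $x=\frac35$ it equals $\frac3{10}k^2-\frac{53}{30}k+\frac{413}{45}>\frac{13}2$, while the right side of \eqref{eq:disc} is at most $\frac{25}4$.

If $v>0$, then \eqref{eq:Gplus} gives $\beta\ge k\big(1+(k-2)v+\frac13\kappa v^2\big)$. For $v\le\frac25$, the resulting lower bound for the left side of \eqref{eq:disc} decreases in $v$. At $v=\frac25$ it equals
\[
\tfrac7{20}+\tfrac{21}{10}k+\tfrac15k^2>\big(1+\tfrac k2\big)^2\ge\big(3-\tfrac2k\big)^2 .
\]
So (a) holds for \emph{all} $N$ when $-\frac35\le v\le\frac25$.

If $\frac25\le v\le\frac35$, then $N\ge-\frac15$. Also $\beta>k$, because $\frac13\kappa v>\frac12\ge2-k$. Hence
\[
\cB\ge kXN^2+\big(\beta-k+\tfrac{4-k}5\big)v^2\ge c(N^2+v^2).
\]

\subsection{Proof of item (b)}
The function $\cF$ is convex and quadratic in $N$, with
\[
\pa_N\cF=2k(2kXN-P),\qquad P=1+(2k-2)v-(4k-3)v^2=X(1+lv)-(2k-2)v^2 .
\]

Let $v=-x\le0$. Where $Y=0$, we have $\cF=2k\cB\ge0$ by the previous subsection. There we also have
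\[
2kXN-P=(k+1)x+(3k-1)x^2-\kappa XG\ge\tfrac23(3+4k-k^2)x^2\ge0,
\]
where we used $x\ge\frac53x^2$ and the bound $XG\le\frac23x^2$ from \eqref{eq:Gminus}. Since $Y$ increases with $N$, convexity gives $\cF\ge0$ whenever $Y\ge0$.

Let $0\le v\le\frac35$. Then $|P|\le X(1+lv)$. Minimizing over $N$, we get
\[
2\cF\ge\Phi:=1+(2k-5)v+(4k^2+3)v^2-(12k^2+6k-5)v^3+2\kappa GV .
\]

Suppose that $V<0$. Then $v<\frac1{2k+1}\le\frac14$, and hence $X^{-k}<\sqrt e<\frac53$ and $(12k^2+6k-5)v\le6k$. Using \eqref{eq:Gplus} and $V\ge-1$, we obtain
\[
\Phi\ge1-2v+\big(\tfrac73k^2-11k+\tfrac{19}3\big)v^2\ge1-2v-7v^2>0 .
\]

Suppose that $V\ge0$. By \eqref{eq:Gplus}, $2G\ge v^2(1+\frac v2)$. Inserting this and writing $k=\frac32+\tau$ with $\tau\ge0$, we get
\begin{align*}
\Phi\ge{}&\big(1-2v+\tfrac{29}4v^2-\tfrac{77}8v^3+\tfrac{19}8v^4-\tfrac{19}4v^5\big)
+\tau\big(2v+6v^2-\tfrac{11}2v^3-\tfrac74v^4-\tfrac{43}4v^5\big)\\
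&+\tau^2\big(3v^2+\tfrac92v^3-\tfrac{11}2v^4-7v^5\big)+\tau^3v^3X(2+v).
\end{align*}
For $0\le v\le\frac35$, the first bracket is at least
\[
1-2v+v^2\big(\tfrac{29}4-10v\big)\ge1-2v+\tfrac54v^2>0 .
\]
The second bracket is at least $2v-v^2\ge0$, and the third is at least $v^2$. Thus $\Phi>0$.\qed

\end{document}
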